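\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\arc}{\mathfrak{A}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{On smooth solutions of $a+b=c$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of solutions of $a+b=c$ in $(\log x)^{\kappa}$-smooth integers up to $x$, for every $\kappa\ge 5.8$. Such a formula was known for $\kappa>8$ under the Generalized Riemann Hypothesis, and unconditionally for $\kappa$ larger than an unspecified constant. We also show that every large $n$ is a sum of three $(\log n)^{5.8}$-smooth numbers.
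\end{abstract}
\maketitle

\section{Introduction}
A positive integer is called \emph{$y$-smooth} if none of its prime factors exceeds $y$. Let $\Ss(x,y)$ be the set of $y$-smooth numbers up to $x$, and let $\Psi(x,y):=\#\Ss(x,y)$. We write $N(x,y)$ for the number of solutions of
\[ a+b=c,\qquad a,b,c\in\Ss(x,y), \]
and $N^*(x,y)$ for the number of these with $\gcd(a,b,c)=1$. Ternary additive problems in smooth numbers were treated by Balog and S\'ark\"ozy \cite{BS}, who showed that every large $n$ is a sum of three $\exp(3\sqrt{\log n\log\log n})$-smooth numbers. Asymptotic formulas for $N(x,y)$ were obtained by de la Bret\`eche and Granville \cite{BG} for $y\ge\exp((\log x)^{2/3+\eps})$, and then by Drappeau \cite{Dr15} for $\log y\gg\sqrt{\log x}\log\log x$.

Our subject is the range $y=(\log x)^\kappa$ with $\kappa>1$ fixed, where $\Psi(x,y)=x^{1-1/\kappa+o(1)}$ and the smooth numbers are polynomially sparse. Erd\H{o}s, Stewart and Tijdeman \cite{EST} conjectured that $a+b=c$ has at least $\exp(s^{2/3-\eps})$ coprime solutions composed of the first $s$ primes. In the same direction, Lagarias and Soundararajan \cite{LS11} introduced the \emph{$xyz$ exponent}
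\[ \kappa_0:=\liminf_{\substack{a+b=c,\ \gcd(a,b,c)=1\\ c\to\infty}}\frac{\log P^+(abc)}{\log\log c}, \]
where $P^+$ denotes the largest prime factor, and conjectured that $\kappa_0=3/2$. Assuming the Generalized Riemann Hypothesis (GRH), they found asymptotic formulas for weighted versions of $N$ and $N^*$ when $\kappa>8$, and deduced that $\kappa_0\le 8$ \cite{LS12}; see \cite{Dr13} for the unweighted counts. Harper \cite{Ha16} then proved the formula for $N$ without any hypothesis, provided that $\kappa$ exceeds a large, unspecified constant.

This leaves two problems: to prove the theorem of Lagarias and Soundararajan unconditionally for all $\kappa>8$, and to go below $8$, even on GRH. We solve both. Let
\[ \kappa_*=5.7951\ldots\quad\text{be the real root of}\quad 2\kappa^3-14\kappa^2+15\kappa-6, \]
and for $2/3<\alpha\le1$, put
\begin{equation}\label{eq:const}
\mathfrak C(\alpha):=\frac{\alpha^3\,\Gamma(\alpha)^2}{(3\alpha-1)\Gamma(2\alpha)}\prod_p\left(1+\frac{p-1}{p(p^{3\alpha-1}-1)}\left(\frac{p-p^\alpha}{p-1}\right)^3\right).
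\end{equation}

\begin{thm}\label{thm:main}
Let $\kappa>\kappa_*$ and $y=(\log x)^\kappa$. As $x\to\infty$,
\[ N(x,y)\sim\mathfrak C(1-1/\kappa)\frac{\Psi(x,y)^3}{x}\qquad\text{and}\qquad N^*(x,y)\sim\frac{N(x,y)}{\zeta(2-3/\kappa)}, \]
uniformly for $\kappa$ in compact subsets of $(\kappa_*,\infty)$.
\end{thm}

In particular, $N^*(x,y)>x$ for large $x$, while at most $x$ solutions have $c\le\sqrt x$. This gives the first assertion below. The second follows on taking $y$ to be the $s$th prime and $\kappa=1/0.1725$.

\begin{cor}
We have $\kappa_0\le\kappa_*<5.8$. For large $s$, the equation $a+b=c$ has at least $\exp(s^{0.1725})$ coprime solutions composed of the first $s$ primes.
\end{cor}

The conjecture that $\kappa_0=3/2$ remains open. Our estimates also apply to the problem of Balog and S\'ark\"ozy.

\begin{thm}\label{thm:three}
Fix $\kappa>\kappa_*$. If $n$ is large and $y=(\log n)^\kappa$, then the number of representations of $n$ as a sum of three $y$-smooth numbers is $\asymp\Psi(n,y)^3/n$.
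\end{thm}

To explain the method, put $\beta=1/\kappa$ and $S(\theta):=\sum_{n\in\Ss(x,y)}e(n\theta)$. For any set $\mathfrak m$ of frequencies, H\"older's inequality and Parseval's identity give
\begin{equation}\label{eq:holder}
\int_{\mathfrak m}|S(\theta)|^3\,d\theta\le\Psi(x,y)\sup_{\theta\in\mathfrak m}|S(\theta)|.
\end{equation}
So we would like to save a power of $x$ over the bound $|S(\theta)|\le x^{1-2\beta}$. Vinogradov's bilinear method is the usual tool for such sums (see \cite{FT,Ha16,Ba,DS}). With two factors of size $\sqrt x$ it gives $x^{3/4-\beta/2+o(1)}$ for typical $\theta$, which suffices when $\kappa>6$. To go further we use factors of unequal size, and we control the resulting off-diagonal terms by an upper bound for the number of pairs of smooth numbers with a given difference.

The required bound for $S(\theta)$ is false near rationals with small denominator. For $\theta$ near a rational with denominator about $Q$, we therefore apply \eqref{eq:holder} to a shorter sum, which runs over a divisor of $n$ of size about $Q^2$. This saves a power of $Q$ at each scale separately. As a result, we need the distribution of primes in progressions only for moduli up to a power of $\log\log x$.

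\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to the nearest integer. The letter $p$ denotes a prime, $P^+(1)=1$, and $\phi$, $\mu$, $\tau$, $\tau_k$ are the Euler, M\"obius and divisor functions. For a set $\Nn$ of positive integers, $\Nn(z):=\Nn\cap[1,z]$. A starred sum runs over primitive Dirichlet characters. Implied constants may depend on the range of $\kappa$ and on any parameter described as fixed.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:three}}
Throughout, $x$ is large and $y=(\log x)^\kappa$, with $\kappa$ in a fixed compact subset of $(\kappa_*,\infty)$. We abbreviate $\Psi(x,y)$ to $\Psi$. Let $\alpha=\alpha(x,y)$ be the saddle point, defined by $\sum_{p\le y}(\log p)/(p^\alpha-1)=\log x$. Then $\alpha=1-1/\kappa+o(1)$ (see Lemma \ref{lem:smooth}), and so
\begin{equation}\label{eq:alpha}
0.8274<\alpha<1.
\end{equation}

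For $X\ge1$ and $\theta\in\R/\Z$, let
\[ L_X(\theta):=\min_{q\ge1}\max\{q,\,X\|q\theta\|\}. \]
Dirichlet's approximation theorem shows that $1\le L_X(\theta)\le\sqrt X$. Put
\[ \arc(Q):=\{\theta: Q\le L_x(\theta)<2Q\},\qquad I(Q):=\frac{x}{\Psi^3}\int_{\arc(Q)}|S(\theta)|^3\,d\theta. \]
The set $\arc(Q)$ has measure $O(Q^2/x)$. We also define
\[ \fs(q):=\frac1{\phi(q)}\sum_{d\mid q}\mu(q/d)d^{1-\alpha}=q^{-\alpha}\prod_{p\mid q}\frac{p-p^\alpha}{p-1},\qquad v(t):=\alpha\int_0^1 s^{\alpha-1}e(ts)\,ds. \]
Splitting the integral at $s=1/(1+|t|)$ and integrating by parts, we see that
\begin{equation}\label{eq:sv}
0\le\fs(q)\le q^{-\alpha},\qquad v(t)\ll(1+|t|)^{-\alpha}.
\end{equation}

Both theorems are consequences of the next three estimates.

\begin{lem}\label{lem:major}
Fix $A>0$. If $\gcd(a,q)=1$ and $q,|t|\le(\log y)^A$, then
\[ S(a/q+t/x)=\Psi\cdot\left(\fs(q)v(t)+O((\log y)^{-A})\right). \]
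\end{lem}

\begin{lem}\label{lem:middle}
Fix a positive integer $C$. If $1\le Q\le y^C$, then $I(Q)\ll(\log y)^{6C+7}Q^{-2/5}$.
\end{lem}

\begin{lem}\label{lem:large}
There are a positive integer $C$ and a number $\delta>0$, depending only on the range of $\kappa$, such that $I(Q)\ll Q^{-\delta}$ for $y^C\le Q\le\sqrt x$.
\end{lem}

\begin{proof}[Deduction of the theorems]
Take $C$ from Lemma \ref{lem:large}, and let $B=5(6C+7)$. If $Q\le(\log y)^B$, then Lemma \ref{lem:major} and \eqref{eq:sv} give $S(\theta)\ll\Psi Q^{-\alpha}$ on $\arc(Q)$, so that $I(Q)\ll Q^{2-3\alpha}$. If $(\log y)^B<Q\le y^C$, then $I(Q)\ll Q^{-1/5}$ by Lemma \ref{lem:middle}. We may assume that $\delta\le1/5$. Summing dyadically, we obtain for every $P\ge1$ that
\begin{equation}\label{eq:minor}
\int_{L_x(\theta)\ge P}|S(\theta)|^3\,d\theta\ll P^{-\delta}\frac{\Psi^3}{x}.
\end{equation}

For fixed $P$ and large $x$, the set where $L_x(\theta)<P$ is the disjoint union of the arcs $\theta=a/q+t/x$, $|t|<P/q$, over reduced fractions $a/q$ modulo $1$ with $q<P$. We apply Lemma \ref{lem:major} on these arcs and \eqref{eq:minor} elsewhere, and then let $P\to\infty$. This gives
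\[ N(x,y)=\int_0^1S(\theta)^2\overline{S(\theta)}\,d\theta=\frac{\Psi^3}{x}\left(\sum_{q\ge1}\phi(q)\fs(q)^3\int_{\R}v(t)^2\overline{v(t)}\,dt+o(1)\right). \]
The sum and integral converge absolutely and uniformly, by \eqref{eq:alpha} and \eqref{eq:sv}. The sum equals the Euler product in \eqref{eq:const}. By Plancherel's theorem, the integral is
\[ \alpha^3\iint_{\substack{s_1,s_2>0\\ s_1+s_2\le1}}\bigl(s_1s_2(s_1+s_2)\bigr)^{\alpha-1}\,ds_1\,ds_2=\frac{\alpha^3\,\Gamma(\alpha)^2}{(3\alpha-1)\Gamma(2\alpha)}. \]
Since $\mathfrak C$ is positive and continuous, the formula for $N(x,y)$ follows.

Next, $N^*(x,y)=\sum_{d\in\Ss(x,y)}\mu(d)N(x/d,y)$. The terms with $d>x^{9/10}$ contribute $O(\Psi x^{1/5})$, which is $o(\Psi^3/x)$. For $d\le x^{9/10}$ we have $y=(\log(x/d))^{\kappa+o(1)}$, and so the formula just proved applies to $N(x/d,y)$. Together with Lemma \ref{lem:smooth} below, it shows that $N(x/d,y)\ll d^{1-3\alpha}N(x,y)$, and that $N(x/d,y)\sim d^{1-3\alpha}N(x,y)$ for fixed $d$. Hence $N^*(x,y)\sim N(x,y)/\zeta(3\alpha-1)$, which proves Theorem \ref{thm:main}.

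For Theorem \ref{thm:three}, take $x=n$, and let $c_q(n)$ be the Ramanujan sum. The same argument yields
\[ \int_0^1S(\theta)^3e(-n\theta)\,d\theta=\frac{\Psi^3}{n}\left(\frac{\alpha^3\Gamma(\alpha)^3}{\Gamma(3\alpha)}\sum_{q\ge1}c_q(n)\fs(q)^3+o(1)\right). \]
The series is $O(1)$ and has an Euler product. If $p^k\parallel n$, the only negative term in the factor at $p$ is $-p^k\fs(p^{k+1})^3$, which is at least $-p^{-3\alpha}$. So the series is at least $1/\zeta(3\alpha)$, and Theorem \ref{thm:three} follows.
\end{proof}

\subsection{Technical preliminaries}
We start with the facts we need about $\Psi(x,y)$. They are contained in \cite[Theorems 1--3]{HT} and \cite[Th\'eor\`eme 2.4]{BT}.

\begin{lem}\label{lem:smooth}
In our range of $x$ and $y$, the following hold.
\begin{enumerate}
\item $\alpha=1-1/\kappa+o(1)$ and $\Psi=x^{1-1/\kappa+o(1)}$.
\item $x^\alpha\prod_{p\le y}(1-p^{-\alpha})^{-1}\ll\Psi\log x$.
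\item $\Psi(x/d,y)=d^{-\alpha}\Psi\cdot(1+O(\log y/\log x))$ for real $d$ with $1/y\le d\le y$.
\item $\Psi(x/d,y)\ll d^{-\alpha}\Psi$ for all real $d\ge1/y$.
\end{enumerate}
\end{lem}

The next two lemmas are convenient forms of classical inequalities.

\begin{lem}\label{lem:min}
If $D,K,X\ge1$ and $L=L_X(\xi)$, then
\[ \sum_{|d|\le D}\min\{K,\|d\xi\|^{-1}\}\ll\left(\frac{DK+X}{L}+D+K\right)\log 2X. \]
\end{lem}

\begin{proof}
By Dirichlet's theorem, there is a reduced fraction $a/q$ with $q\le X/L$ and $|q\xi-a|<L/X$. The definition of $L$ forces $q\ge L$. Since $|\xi-a/q|\le q^{-2}$, each block of $q$ consecutive values of $d$ contributes $O(K+q\log 2q)$. There are $O(D/q+1)$ blocks.
\end{proof}

\begin{lem}\label{lem:sieve}
For a positive integer $b$, real numbers $F,H\ge1$, and complex numbers $a_n$,
\[ \sum_{\substack{f\le F\\ b\mid f}}\ \sideset{}{^*}\sum_{\chi\bmod f}\Bigl|\sum_{n\le H}a_n\chi(n)\Bigr|^2\ll\left(H+\frac{F^2}{b}\right)\sum_{n\le H}|a_n|^2. \]
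\end{lem}

\begin{proof}
Distinct reduced fractions whose denominators are multiples of $b$ not exceeding $F$ are at least $b/F^2$ apart. Use this spacing in the usual deduction of the multiplicative large sieve from the additive one (see \cite[Theorems 7.7 and 7.13]{IK}).
\end{proof}

The following lemma transfers cubic moment bounds from short sums to long ones.

\begin{lem}\label{lem:dilate}
Let $Q\ge1$ and $Q^2\le Z\le x$. For each positive integer $l\le x/Z$, let $F_l$ be a trigonometric polynomial and let $w_l\ge0$. Suppose that for all $l$ and all positive integers $g,h,t$,
\begin{gather}
\sum_{\substack{l\le x/(hZ)\\ g\mid l}}w_l\le W(gh)^{-\alpha},\label{eq:H1}\\
Z\int_{L_Z(\xi)\ge Q/(4t)}|F_l(\xi)|^3\,d\xi\le Jt^{12/25}w_l^3.\label{eq:H2}
\end{gather}
Then for each fixed $\eps>0$,
\[ x\int_{\arc(Q)}\Bigl|\sum_{l\le x/Z}F_l(l\theta)\Bigr|^3\,d\theta\ll Q^\eps JW^3. \]
\end{lem}

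\begin{proof}
For $\theta\in\arc(Q)$, let $q=q(\theta)$ be the least integer attaining the minimum in $L_x(\theta)$. Then
\[ \theta=a/q+\lambda,\qquad\gcd(a,q)=1,\qquad Q\le\max\{q,\,xq|\lambda|\}<2Q. \]
Given $l$, let $h$ be the power of $2$ with $x/(2hZ)<l\le x/(hZ)$. For $g\mid l$, let $\arc_{l,g}$ be the set of $\theta\in\arc(Q)$ with $\gcd(l,q(\theta))=g$.

We first show that
\begin{equation}\label{eq:height}
L_Z(l\theta)\ge\frac{Q}{4gh}\qquad(\theta\in\arc_{l,g}).
\end{equation}
Let $r$ be a positive integer below $Q/(4gh)$. Then $rl|\lambda|\le Q^2/(2qZ)\le1/(2q)$. If $q\nmid rl$, it follows that $\|rl\theta\|\ge1/(2q)$, and so $Z\|rl\theta\|\ge Q/4$. If $q\mid rl$, then $q/g$ divides $r$. In that case $q<Q$, whence $xq|\lambda|\ge Q$ and
\[ Z\|rl\theta\|=Zrl|\lambda|\ge\frac{xq|\lambda|}{2gh}\ge\frac{Q}{2gh}. \]
This proves \eqref{eq:height}.

We next show that the map $\theta\mapsto l\theta$ is at most $12g$-to-one on $\arc_{l,g}$. Fix a real number $\xi$. If $l\theta\equiv\xi\pmod1$, then $\xi=a'/q'+l\lambda$, where
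\[ q'=q/g<2Q,\qquad a'\equiv a(l/g)\pmod{q'},\qquad|q'\xi-a'|\le2/Q. \]
Both $a$ and $l/g$ are prime to $q'$, and hence so is $a'$. For two distinct pairs $(a_1',q_1')$, $(a_2',q_2')$ of this kind, we have $0<|a_1'q_2'-a_2'q_1'|\le8$. The pairs therefore give distinct points of the projective line modulo $11$, and there are at most $12$ of them. Each pair determines $q$, $\lambda$, and the class of $a$ modulo $q'$, leaving at most $g$ choices for $\theta$.

Changing variables, and using \eqref{eq:height} and \eqref{eq:H2}, we find that
\[ x\int_{\arc_{l,g}}|F_l(l\theta)|^3\,d\theta\le\frac{12gx}{l}\int_{L_Z(\xi)\ge Q/(4gh)}|F_l(\xi)|^3\,d\xi\le24J(gh)^{37/25}w_l^3. \]
Let $T_g(\theta)$ be the sum of $F_l(l\theta)$ over those $l$ with $\gcd(l,q(\theta))=g$. By Minkowski's inequality and \eqref{eq:H1},
\[ \Bigl(x\int_{\arc(Q)}|T_g(\theta)|^3\,d\theta\Bigr)^{1/3}\ll J^{1/3}W\sum_{h=1,2,4,\dots}(gh)^{37/75-\alpha}\ll J^{1/3}Wg^{-1/3}, \]
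since $\alpha>62/75$ by \eqref{eq:alpha}. Finally, $T_g(\theta)$ vanishes unless $g\mid q(\theta)$, and so H\"older's inequality gives
\[ \Bigl|\sum_lF_l(l\theta)\Bigr|^3\le\tau(q(\theta))^2\sum_{g<2Q}|T_g(\theta)|^3. \]
The lemma follows on integrating and using the divisor bound.
\end{proof}

Our last preliminary is a version of Ramar\'e's identity (see \cite[\S17.3]{FI}). It extracts a bounded number of prime factors at a cost of only a power of $\log y$.

\begin{lem}\label{lem:ramare}
Fix a positive integer $j$, and put $Z=(y^2/8)^j$. Let $\Dd_1$ and $\Dd_2$ be the sets of products of $j$ distinct primes from $(y/4,y/2]$ and from $(y/2,y]$, respectively. There are numbers $\rho_l\ge0$ such that, uniformly for $z\le x$ and real $\theta$,
\begin{equation}\label{eq:ramare}
\sum_{n\in\Ss(z,y)}e(n\theta)=\sum_{l\le x/Z}\rho_l\sum_{\substack{m_1\in\Dd_1,\ m_2\in\Dd_2\\ \gcd(m_1m_2,l)=1\\ m_1m_2\le z/l}}e(lm_1m_2\theta)+O\bigl(\Psi e^{-\sqrt{\log x}}\bigr),
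\end{equation}
and such that for all positive integers $g$ and $h$,
\begin{equation}\label{eq:rho}
Z\sum_{\substack{l\le x/(hZ)\\ g\mid l}}\rho_l\ll(\log y)^{2j}(gh)^{-\alpha}\Psi.
\end{equation}
\end{lem}

\begin{proof}
For $i=1,2$, let $\omega_i(n)$ count the primes in the $i$th interval which divide $n$ exactly once. Put
\[ \rho_l:=\binom{\omega_1(l)+j}{j}^{-1}\binom{\omega_2(l)+j}{j}^{-1} \]
if $l$ is $y$-smooth, and $\rho_l:=0$ otherwise. Consider the sum of $\rho_l$ over the factorizations $n=lm_1m_2$ with $m_i\in\Dd_i$ and $\gcd(m_1m_2,l)=1$. It equals $1$ if $n$ is $y$-smooth and $\omega_1(n),\omega_2(n)\ge j$, and it equals $0$ otherwise. Note also that $Z<m_1m_2\le4^jZ$.

The sum of $p^{-\alpha}$ over either interval is $\gg y^{1-\alpha}/\log y=(\log x)^{1+o(1)}$. So by Lemma \ref{lem:smooth}(ii), the number of $n\in\Ss(x,y)$ with $\omega_i(n)<j$ is at most
\[ x^\alpha\sum_{P^+(n)\le y}\frac{2^{j-\omega_i(n)}}{n^\alpha}\ll\Psi\log x\prod_p\left(1-\frac{1-p^{-\alpha}}{2p^\alpha}\right)\ll\Psi e^{-\sqrt{\log x}}, \]
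where the product is over the $i$th interval. This proves \eqref{eq:ramare}.

Each $l\le x$ has $O(\log x)$ prime factors, and so it is coprime to $\gg Z/(\log y)^{2j}$ of the products $m_1m_2$. The left side of \eqref{eq:rho} is therefore $\ll(\log y)^{2j}$ times the number of $y$-smooth multiples of $g$ up to $4^jx/h$. Now apply Lemma \ref{lem:smooth}(iv).
\end{proof}

\subsection{Proof of Lemma \ref{lem:major}}
We use Lemma \ref{lem:ramare} with $j=1$ and $\theta=a/q$. For given $l$ and $m_1$, the variable $m_2$ runs over the primes in a subinterval of $(y/2,y]$, apart from $O(\log x)$ primes dividing $l$. By the Siegel--Walfisz theorem, the sum over $m_2$ changes by $O(y(\log y)^{-2A-2})$ when $a$ is replaced by any other reduced residue modulo $q$. By \eqref{eq:rho} with $g=h=1$, the left side of \eqref{eq:ramare} then changes by $O(\Psi(\log y)^{-2A})$. Averaging over $a$, we obtain for $0<z\le x$ that
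\[ \sum_{n\in\Ss(z,y)}e(an/q)=\frac1{\phi(q)}\sum_{d\mid q}d\mu(q/d)\Psi(z/d,y)+O(\Psi(\log y)^{-2A}). \]
We have $\Psi(z/d,y)=(z/dx)^\alpha\Psi+O(\Psi\log y/\log x)$. This follows from Lemma \ref{lem:smooth}(iii) when $z/d\ge x/y$, and from Lemma \ref{lem:smooth}(iv) otherwise. Hence
\[ \sum_{n\in\Ss(z,y)}e(an/q)=\fs(q)(z/x)^\alpha\Psi+O(\Psi(\log y)^{-2A}), \]
and the lemma follows by partial summation.

\subsection{Proof of Lemma \ref{lem:middle}}
Apply Lemma \ref{lem:ramare} with $j=C+1$ and $z=x$, so that $Q^2\le Z\le x$. The error term in \eqref{eq:ramare} contributes $O(Q^2e^{-3\sqrt{\log x}})$ to $I(Q)$, which is negligible. The main term is $\sum_lF_l(l\theta)$, where
\[ F_l(\xi):=\rho_l\sum_{m_1,m_2}e(m_1m_2\xi) \]
and $m_1,m_2$ are restricted as in \eqref{eq:ramare}. Put $w_l:=\rho_lZ$. By \eqref{eq:rho}, condition \eqref{eq:H1} holds with $W\ll\Psi(\log y)^{2j}$.

We apply the Cauchy--Schwarz inequality in $m_1$, extend that variable to all positive integers up to $y^j$, and expand the square. By Lemma \ref{lem:min} and the bound $L_Z(\xi)\le\sqrt Z$,
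\[ |F_l(\xi)|^2\le\rho_l^2y^{2j}\sum_{|d|\le y^j}\min\{y^j,\|d\xi\|^{-1}\}\ll\frac{w_l^2\log y}{L_Z(\xi)}. \]
The products $m_1m_2$ are distinct, and so $Z\int_0^1|F_l|^2\ll w_l^2$. Since $L_Z(\xi)^{-1/2}\le L_Z(\xi)^{-12/25}$, condition \eqref{eq:H2} holds with $J\ll Q^{-12/25}\log y$. Lemma \ref{lem:dilate} now gives $I(Q)\ll(\log y)^{6j+1}Q^{-2/5}$, as required.

\subsection{Smooth numbers with a given difference}\label{sec:pairs}
We now prepare for the proof of Lemma \ref{lem:large}. In this subsection, $\Nn$ is the multiplicative semigroup generated by an arbitrary set of primes not exceeding $y$, with $1\in\Nn$. We suppose that
\begin{equation}\label{eq:density}
\#\Nn(Z)\le Z^\sigma,\qquad\text{where}\quad\sigma=1-\beta,\quad0\le\beta\le1/5,
\end{equation}
and we put
\begin{equation}\label{eq:gamma}
\gamma:=\frac{\beta(1-2\beta)}{2(1-\beta)},\qquad\eta:=\frac{\gamma}{2-\gamma}.
\end{equation}
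We write $X_1\lesssim X_2$ if for every $\eps>0$ there is a $C$ such that $X_1\le Z^\eps X_2$ whenever $Z\ge y^C$. The constant $C$ depends only on $\eps$ and on the fixed integer $k$ appearing in the proofs; in particular, it does not depend on $\Nn$ or $\beta$. Thus $\lesssim$ absorbs bounded powers of $y$ and of $\log Z$, as well as divisor functions of integers of size $Z^{O(1)}$.

We often use the fact that an element of $\Nn$ exceeding $R\ge1$ has a divisor in $(R,Ry]$, and a divisor in $(R/y,R]$. First we show that \eqref{eq:density} extends to other scales.

\begin{lem}\label{lem:regular}
For $1\le z\le Z^2$, we have $\#\Nn(z)\lesssim z^\sigma$.
\end{lem}

\begin{proof}
Fix a positive integer $k$. By repeatedly removing a divisor in $(Z/y,Z]$, we can write each element of $\Nn(z^k)$ as a product of at most $1+k\log z/\log(Z/y)$ elements of $\Nn(Z)$. So
\[ (\#\Nn(z))^k\le\sum_{n\in\Nn(z^k)}\tau_k(n)\lesssim Z^{\sigma(1+k\log z/\log(Z/y))}\lesssim Z^\sigma z^{k\sigma}. \]
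Hence $\#\Nn(z)\lesssim Z^{1/k}z^\sigma$, and $k$ may be taken arbitrarily large.
\end{proof}

The next lemma is what takes us below $\kappa=6$. De la Bret\`eche and Drappeau \cite{BD} bounded the number of consecutive smooth numbers by means of their distribution to smooth moduli, when $y$ is at least a large power of $\log x$; see also \cite{Pa}. We follow the same plan, but we need explicit exponents. We obtain these from large sieve bounds for moments of character sums, as in the work of Harper \cite{Ha11} and of Ha and Soundararajan \cite{HS} on $S$-unit equations.

\begin{lem}\label{lem:pairs}
Uniformly for $1\le M\le Z$ and positive integers $d$,
\[ \#\{m: m,\ m+d\in\Nn(M)\}\lesssim M^{\sigma-\gamma}. \]
\end{lem}

\begin{proof}
We may assume that $d\le M$. There are $\tau(d)\lesssim1$ possibilities for $\gcd(m,d)$. After dividing through by this factor, we need only count those $m$ which are prime to $d$. Define $R$ by
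\[ R^\sigma=M^{1/2-\beta},\qquad\text{so that}\qquad1\le R\le M^{1/2}\quad\text{and}\quad R^\beta=M^\gamma. \]
The number of $m$ with $m+d\le R$ is $\lesssim R^\sigma\le M^{\sigma-\gamma}$. For the others, $m+d$ has a divisor $r\in\Nn\cap(R,Ry]$, and $r$ is prime to $d$.

Fix a positive even integer $k$, and let $U=yM^{1/k}$. Every $m\in\Nn(M)$ is a product of $k$ elements of $\Nn(U)$. Detecting the congruence $m\equiv-d\pmod r$ with characters, we see that the remaining count is at most
\begin{equation}\label{eq:chars}
\sum_{r\in\Nn\cap(R,Ry]}\frac1{\phi(r)}\sum_{\chi\bmod r}\Bigl|\sum_{u\in\Nn(U)}\chi(u)\Bigr|^k.
\end{equation}
Write $r=fs$, where $f$ is the conductor of $\chi$, and put
\[ A_s(\chi):=\sum_{\substack{u\in\Nn(U)\\ \gcd(u,s)=1}}\chi(u),\qquad\Sigma(F,s):=\sum_{\substack{f\in\Nn\\ F\le f<2F}}\ \sideset{}{^*}\sum_{\chi\bmod f}|A_s(\chi)|^k. \]
We claim that
\begin{equation}\label{eq:claim}
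\Sigma(F,s)\lesssim F^\sigma M^{\sigma+1/k}\qquad(1\le F\le Ry).
\end{equation}
For each dyadic $F$ there are $\lesssim(R/F)^\sigma$ values of $s$, by Lemma \ref{lem:regular}. Also $1/\phi(r)\lesssim1/R$. So \eqref{eq:claim} shows that \eqref{eq:chars} is $\lesssim R^{\sigma-1}M^{\sigma+1/k}=M^{\sigma-\gamma+1/k}$. As $k$ is arbitrary, this will prove the lemma.

For $0\le j\le k/2$, the power $A_s(\chi)^j$ is a character sum of length $U^j$. Its coefficients are nonnegative and $\lesssim1$, and their sum is $\lesssim U^{j\sigma}$. The sum of their squares is therefore $\lesssim U^{j\sigma}$.

Suppose first that $F\le M^{1/4}$. Let $j\ge0$ be the least integer with $M^{j/k}\ge F^2$. Then $j\le k/2$ and $F^2\le U^j\lesssim F^2M^{1/k}$. We bound $k-2j$ of the factors $|A_s(\chi)|$ trivially and apply Lemma \ref{lem:sieve} with $b=1$, obtaining
\[ \Sigma(F,s)\lesssim U^{(k-2j)\sigma}\,U^{j}\,U^{j\sigma}=U^{k\sigma+j\beta}\lesssim M^{\sigma+1/k}F^{2\beta}. \]
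Since $2\beta\le\sigma$, this gives \eqref{eq:claim}.

Now suppose that $M^{1/4}<F\le Ry$. Let $E=F^2/M^{1/2}$, so that $1<E\le Fy$. Each $f$ in the sum has a divisor $b\in\Nn\cap[E/y,E]$; if $f\le E$, we may take $b=f$. There are $\lesssim E^\sigma$ such $b$. For each of them we apply Lemma \ref{lem:sieve} to $A_s(\chi)^{k/2}$, noting that $U^{k/2}+F^2/b\lesssim M^{1/2}$. Thus
\[ \Sigma(F,s)\lesssim E^\sigma M^{1/2}M^{\sigma/2}=F^{2\sigma}M^{1/2}\lesssim F^\sigma R^\sigma M^{1/2}=F^\sigma M^\sigma. \]
So \eqref{eq:claim} holds in both cases.
\end{proof}

\begin{lem}\label{lem:expsum}
Uniformly for $z\le Z$ and real $\xi$,
\[ \Bigl|\sum_{n\in\Nn(z)}e(n\xi)\Bigr|^2\lesssim Z^\sigma\left(Z^{(1-\eta)/2}+\frac{Z^{1-\eta}}{L_Z(\xi)}\right). \]
\end{lem}

\begin{proof}
Let $M=Z^{(1+\eta)/2}$ and $K=Z^{(1-\eta)/2}$. By \eqref{eq:gamma},
\[ MK=Z,\qquad M^\gamma=Z^\eta,\qquad M^{1-\gamma}=K. \]
The terms with $n\le M$ contribute $\lesssim M^\sigma$ to the sum. This is acceptable, because $\eta\le1/3$ gives $M^{2\sigma}\le Z^\sigma K$.

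If $n>M$, list the prime factors of $n$ in nonincreasing order. Let $m$ be the first partial product to exceed $M$, and write $n=mu$. Fix the least prime factor $p$ of $m$; there are at most $y$ choices. Then $m$ runs over a subset of $\Nn(My)$ depending only on $p$, and $u$ runs over the $p$-smooth elements of $\Nn(K)$. The only condition linking them is $mu\le z$.

We apply the Cauchy--Schwarz inequality in $u$, and then extend $u$ to all positive integers up to $K$. The square of the absolute value of the sum belonging to $p$ is at most
\[ \#\Nn(K)\sum_{m,m'\in\Nn(My)}\min\{K,\|(m-m')\xi\|^{-1}\}. \]
By Lemmas \ref{lem:regular}, \ref{lem:pairs} and \ref{lem:min}, this is
\begin{align*}
&\lesssim K^\sigma\Bigl(M^\sigma K+M^{\sigma-\gamma}\sum_{1\le d\le My}\min\{K,\|d\xi\|^{-1}\}\Bigr)\\
&\lesssim Z^\sigma\left(K+M^{-\gamma}\left(M+\frac{Z}{L_Z(\xi)}\right)\right),
\end{align*}
and the result follows.
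\end{proof}

\subsection{Proof of Lemma \ref{lem:large}}
Put $Z=Q^2$, so that $Z\le x$. We keep the notation $\lesssim$ of \S\ref{sec:pairs}. For a $y$-smooth number $l$, let $\Nn_l$ be the semigroup generated by the primes in $[P^+(l),y]$.

Factor each $n\in\Ss(x,y)$ as $n=lm$ in the following way. If $n\le Z$, take $m=n$. Otherwise, list the prime factors of $n$ in nonincreasing order, and let $m$ be the first partial product to exceed $Z$. Then $S(\theta)=\sum_{l\in\Ss(x/Z,y)}F_l(l\theta)$, where
\begin{equation}\label{eq:Fl}
F_l(\xi):=\sum_{P^+(l)\le p\le y}\ \sum_{\substack{m'\in\Nn_p\\ Z/p<m'\le\min\{Z,\,x/(lp)\}}}e(pm'\xi),
\end{equation}
except that $F_1$ contains the additional sum $\sum_{m\in\Nn_1(Z)}e(m\xi)$. Put
\[ w_l:=\max\{Z^\alpha,\ \#\Nn_l(Z)\}. \]
For $l$ which are not $y$-smooth, set $F_l=0$ and $w_l=0$. We verify the hypotheses of Lemma \ref{lem:dilate}.

By Lemma \ref{lem:smooth}(iv), the sum of $Z^\alpha$ over the $y$-smooth multiples $l\le x/(hZ)$ of $g$ is $\ll(gh)^{-\alpha}\Psi$. The sum of $\#\Nn_l(Z)$ over the same $l$ counts pairs $(l,m)$ with $m\in\Nn_l(Z)$. For such a pair, $lm$ is a $y$-smooth multiple of $g$ not exceeding $x/h$. Each value of $lm$ arises $O(\log Z)$ times, since $m$ is the product of the $i$ largest prime factors of $lm$ for some $i\ll\log Z$. A second application of Lemma \ref{lem:smooth}(iv) shows that \eqref{eq:H1} holds with $W\ll\Psi\log Z$.

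To check \eqref{eq:H2}, take a $y$-smooth $l$ and write $w_l=Z^{1-\beta}$. By Lemma \ref{lem:smooth}(i),
\[ 0\le\beta\le1-\alpha\le\beta_1 \]
for some fixed $\beta_1<1/\kappa_*<0.1726$. Let $\gamma$ and $\eta$ be as in \eqref{eq:gamma}. Condition \eqref{eq:density} holds for $\Nn_l$, and hence for each $\Nn_p$ occurring in \eqref{eq:Fl}. The frequencies of $F_l$ are distinct elements of $\Nn_l(Zy)$, and so Lemma \ref{lem:regular} gives
\begin{equation}\label{eq:trivial}
|F_l(\xi)|\lesssim w_l,\qquad Z\int_0^1|F_l(\xi)|^2\,d\xi\lesssim Zw_l=Z^\beta w_l^2.
\end{equation}

Each inner sum in \eqref{eq:Fl} is a difference of two sums of the type in Lemma \ref{lem:expsum}, and $L_Z(p\xi)\ge L_Z(\xi)/p$. That lemma also covers the additional sum in $F_1$. So if $L_Z(\xi)\ge Q/(4t)$, then
\[ |F_l(\xi)|^2\lesssim w_l^2\left(Z^{\beta-1/2-\eta/2}+tZ^{\beta-1/2-\eta}\right). \]
We combine this with the first bound in \eqref{eq:trivial}, using $\min\{1,V\}^{1/2}\le V^{12/25}$, to get
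\[ |F_l(\xi)|\lesssim w_l\left(Z^{\beta/2-1/4-\eta/4}+\bigl(tZ^{\beta-1/2-\eta}\bigr)^{12/25}\right). \]
Multiplying by the second bound in \eqref{eq:trivial}, we arrive at
\begin{equation}\label{eq:cubic}
Z\int_{L_Z(\xi)\ge Q/(4t)}|F_l(\xi)|^3\,d\xi\lesssim t^{12/25}w_l^3\left(Z^{(6\beta-1-\eta)/4}+Z^{(37\beta-6-12\eta)/25}\right).
\end{equation}

Both exponents of $Z$ are negative. Indeed, $1+\eta=2/(2-\gamma)$, and so $6\beta<1+\eta$ is equivalent to
\[ 6\beta^3-15\beta^2+14\beta-2<0. \]
This cubic is increasing and vanishes at $1/\kappa_*$, so the inequality holds for $\beta\le\beta_1$. For the second exponent, $\beta<0.1726$ implies that $\eta\ge\gamma/2\ge0.1975\beta$. Hence $37\beta-12\eta\le34.63\beta<5.98$.

By continuity, there is a $\delta>0$ such that both exponents in \eqref{eq:cubic} are at most $-\delta$ for all $\beta\in[0,\beta_1]$. Thus \eqref{eq:H2} holds with $J\lesssim Z^{-\delta}=Q^{-2\delta}$. If $C$ is large enough and $Q\ge y^C$, we therefore have $J\le Q^{-3\delta/2}$. Lemma \ref{lem:dilate}, with $\eps=\delta/4$, yields
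\[ I(Q)\ll Q^{-5\delta/4}(\log Q)^3\ll Q^{-\delta}. \]
This proves Lemma \ref{lem:large}, and with it Theorems \ref{thm:main} and \ref{thm:three}.

\medskip
{\bf Remarks.} Taking $P=1$ in \eqref{eq:minor} shows that $\int_0^1|S(\theta)|^3\,d\theta\ll\Psi^3/x$ for $\kappa>\kappa_*$. For recent work on the fourth moment, which is the additive energy of the smooth numbers, see \cite{HMS}. Our constants are ineffective, owing to the use of the Siegel--Walfisz theorem. Lemma \ref{lem:pairs} cannot hold in general with $\gamma>\beta$, and with $\gamma=\beta$ the condition $6\beta<1+\eta$ would become $\kappa>3+\sqrt6=5.449\ldots$. So improvements to that lemma alone cannot bring us near the conjectured value $\kappa_0=3/2$.

\end{document}
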